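\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Rl}{\mathbb R}
\newcommand{\Ir}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\mass}{\mathfrak m}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A Smarr inequality for ALF manifolds.}
\author{Claude}
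\date{Autonomous unpublished manuscript}

\begin{abstract}
On a manifold with nonnegative Ricci curvature that is asymptotic to
$\Rl^m\times\Sph^1$, possibly with a twist, we bound the mass from above by the area
of any codimension two set linking the circle at infinity. The bound is sharp and
requires no symmetry. Among non-flat untwisted Ricci flat manifolds with $m\le 7$,
equality characterizes the Schwarzschild metric. It follows that in these dimensions
the Schwarzschild metric has the least action among non-flat time symmetric instantons.
\end{abstract}

\maketitle

\section*{Introduction.}

For $m\ge3$ and $\gamma>0$, the Riemannian Schwarzschild metric
$$
g_\gamma=\frac{dr^2}{1-(\gamma/r)^{m-2}}+r^2g_{\Sph^{m-1}}
+\Big(1-(\gamma/r)^{m-2}\Big)dt^2,
\qquad t\in\Rl/L\Ir,\quad L=\frac{4\pi\gamma}{m-2},
$$
is a complete Ricci flat metric on $\Rl^2\times\Sph^{m-1}$, asymptotic to
$\Rl^m\times\Sph^1$. Let $\omega_m$ be the volume of $\Sph^{m-1}$. The mass
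$\mass=\frac12\gamma^{m-2}$ and the area $\abs\Sigma=\omega_m\gamma^{m-1}$ of the
sphere $\Sigma=\{r=\gamma\}$ are related by Smarr's formula \cite{Sma}:
$$
(m-2)\,\omega_mL\,\mass=2\pi\abs\Sigma .
$$
Formulas of this kind are obtained by integrating the Bochner identity of a Killing
field \cite{GH}, and they turn into inequalities under energy conditions \cite{Heu}.

V. Minerbe \cite{Min} defined a mass for manifolds asymptotic to a circle fibration over
$\Rl^m$. He proved that it is nonnegative when $\Ric\ge0$, and zero only on the flat
$\Rl^m\times\Sph^1$. This settles the rigidity of the flat model. The corresponding
question for the Schwarzschild metric is open: is it the only non-flat Ricci flat metric
asymptotic to $\Rl^m\times\Sph^1$? For $m=3$, this is Conjecture 8.1 of M. Li and S. Sun
\cite{LS}. The known characterizations assume a circle action \cite{MS,AADNS}, a
Hermitian structure \cite{Li}, or closeness to the model \cite{BGL}. Recent mass
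inequalities are lower bounds, under topological or symmetry assumptions \cite{KW,AKK}.

Here we show that one half of Smarr's formula holds without any Killing field, and that
the other half forces the metric to be Schwarzschild. We first describe the setting. Fix
$m\ge3$, $L>0$ and $\Theta\in SO(m)$. Let $\XX$ be the quotient of
$\{(x,t)\in\Rl^m\times\Rl,\ \abs x>1\}$ by $(x,t)\mapsto(\Theta x,t+L)$. Put
$$h=dx^2+dt^2,\qquad T=\partial_t,\qquad r=\abs x.$$
A complete connected oriented manifold $(M^{m+1},g)$ is called \emph{AF} if the complement
of a compact set is identified with $\XX$ in such a way that $k:=g-h$ obeys
$$
k=\OO(r^{2-m}),\qquad Dk=\OO(r^{1-m}),\qquad D^2k=\OO(r^{-m}).
$$
It is \emph{untwisted} if $\Theta$ is the identity. The untwisted case is that of the
trivial fibration in \cite{Min}. Twisted ends occur in the Kerr metrics and in the
instantons of \cite{CT,LS}. The \emph{mass} $\mass$ is Minerbe's mass $\mu^{GB}$ divided
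by $m$; see (\ref{defmass}).

The \emph{circle at infinity} is a generator of $\pi_1(\XX)=\Ir$, drawn far out in the
end. A compact set $\Sigma\subset M$ \emph{links} it if this circle is not zero in
$H_1(M\setminus\Sigma;\Rl)$. For instance, every closed oriented submanifold homologous
to the sphere $\Sph^{m-1}$ at infinity has this property. The \emph{area} of $\Sigma$ is
$$
\abs\Sigma:=\limsup_{s\to0}\frac{\vol\{\operatorname{dist}(\cdot,\Sigma)<s\}}{\pi s^2},
$$
which is the usual area for a submanifold of codimension two.

\begin{mainthm}\label{thmA}
Let $(M^{m+1},g)$, $m\ge3$, be an AF manifold with nonnegative Ricci curvature. Then
every compact set $\Sigma$ linking the circle at infinity satisfies
\begin{equation}\label{smarr}\tag{S}
(m-2)\,\omega_mL\,\mass\le2\pi\abs\Sigma .
\end{equation}
\end{mainthm}

In the untwisted four-dimensional case, Minerbe's theorem is thus completed into
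$0\le\mass\le\abs\Sigma/2L$. The Euclidean action of a Ricci flat AF manifold is
$\omega_mL\mass/8\pi$. So in dimension four the action is at most a quarter of the least
area in the homology class of the sphere at infinity.

\begin{mainthm}\label{thmB}
Let $(M^{m+1},g)$, $3\le m\le7$, be an untwisted Ricci flat AF manifold. If equality holds
in \eqref{smarr} for some $\Sigma$, then $(M,g)$ is the flat $\Rl^m\times\Sph^1$ or the
Schwarzschild manifold.
\end{mainthm}

The uniqueness conjecture is therefore equivalent to the existence of a linking set that
saturates \eqref{smarr}.

Although \eqref{smarr} is an upper bound, it leads to a sharp lower bound. An untwisted AF
manifold is called \emph{time symmetric} if it has an isometry equal to
$(x,t)\mapsto(x,-t)$ near infinity. Instantons with such a reflection are the ones that
describe tunnelling \cite{GHa}, and the Schwarzschild metric is the one that Gross, Perry
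and Yaffe used to describe the decay of hot flat space \cite{GPY}. Our third result says
that no competitor has smaller action.

\begin{mainthm}\label{thmC}
Let $(M^{m+1},g)$, $3\le m\le7$, be a time symmetric untwisted AF manifold that is Ricci
flat and not flat. Then
$$
\mass\ge\frac12\Big(\frac{(m-2)L}{4\pi}\Big)^{m-2},
$$
with equality exactly when $(M,g)$ is the Schwarzschild manifold.
\end{mainthm}

In dimension four the bound reads $\mass\ge L/8\pi$. For static metrics it goes back to
Israel \cite{Isr}. In Theorem \ref{thmC}, a single reflection replaces the Killing field,
and nothing is assumed on the topology. We do not prove the uniqueness conjecture itself,
and we do not know how to remove the reflection. Non-trivial fibrations, such as the
Taub-NUT end, are not treated. The restriction $m\le7$ comes only from two quoted results,
the uniqueness of static black holes and the Riemannian Penrose inequality (on the latter
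in higher dimension, see \cite{BZ}).

The idea is to replace the Killing field by the unit normal $n$ to a foliation of
$M\setminus\Sigma$ by minimal hypersurfaces, asymptotic to the slices $t=\text{const}$.
The vector field $\nabla_nn$ then has nonnegative divergence. Its flux at infinity is
given by the mass. Its flux near $\Sigma$ is bounded by $2\pi\abs\Sigma$, merely because
$\abs n\le1$. Such a foliation need not exist, so we work with minimal graphs in
$M\times\Rl$. This is the elliptic regularization of \cite{ES,HI}. The use of level sets of
circle valued maps in a Bochner formula is inspired by D. Stern \cite{Ste}, who deals with
harmonic maps and scalar curvature.

Section 1 identifies the mass with a Komar flux. Section 2 builds the minimal graphs and
proves Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in sections 3 and
4, and section 5 tests the statements on explicit metrics.

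Repeated indices are summed. The indices $i,j$ refer to the coordinates $x$, and $a,b,c$ to
all coordinates. We write $S_R=\{r=R\}$, we let $B_R$ be the compact region it bounds, and
we take $\Delta=\Div\nabla$.

\section{The mass as a flux.}

\subsection{Two boundary integrals.}

With $\nu=x/r$ and the measure induced by $h$, set
$$
\cA(r)=\int_{S_r}(\partial_jk_{ij}-\partial_ik_{jj})\,\nu_i,
\qquad
\cK(r)=\frac12\int_{S_r}\partial_rk_{tt}.
$$
Both functions are bounded. The mass of \cite{Min}, whose expression also makes sense on
twisted ends, is
\begin{equation}\label{defmass}
\mu^{GB}=m\,\mass=\frac1{\omega_mL}\limsup_{r\to\infty}\big(\cA(r)-\cK(r)\big).
\end{equation}
The next lemma is a version of the equality of the ADM and Komar masses \cite{Bei}. It
relies on the expression of the mass through the Einstein tensor \cite{AH}.

\begin{lem}\label{komar}
If $\Ric\ge0$, then $\cA$ and $\cK$ have limits at infinity, namely
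$$
\cA_\infty=2(m-1)\,\omega_mL\,\mass,\qquad \cK_\infty=(m-2)\,\omega_mL\,\mass .
$$
\end{lem}

\begin{proof}
We start from
$$
2\Ric_{ab}=\partial_c\partial_ak_{bc}+\partial_c\partial_bk_{ac}
-\partial_c\partial_ck_{ab}-\partial_a\partial_bk_{cc}+\OO(r^{2-2m}).
$$
Since $T$ is a Killing field of $h$ tangent to $S_r$ and preserving $\nu$, the terms
containing $\partial_t$ disappear from the integrals below. We get
\begin{equation}\label{fluxes}
\begin{aligned}
\int_{S_r}\Ric(T,T)&=-\cK'(r)+\OO(r^{1-m}),\\
\int_{S_r}\Scal&=(\cA-2\cK)'(r)+\OO(r^{1-m}).
\end{aligned}
\end{equation}
Let $G=\Ric-\frac12\Scal\,g$ and $N=k_{tt}/2$. Up to terms containing $\partial_t$ and an
error $\OO(r^{2-2m})$,
$$G_{ij}=G'_{ij}+\delta_{ij}\partial_l\partial_lN-\partial_i\partial_jN,$$
where $G'$ is the linearized Einstein tensor of $k_{ij}(\cdot,t)$ on $\Rl^m$. Extend
$k_{ij}(\cdot,t)$ smoothly over the ball. The tensor $G'$ is divergence free and has trace
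$(1-\frac m2)(\partial_i\partial_jk_{ij}-\partial_i\partial_ik_{jj})$. The divergence
theorem, applied to $G'(x,\cdot)$ for each $t\in[0,L]$, gives
\begin{equation}\label{einstein}
r\int_{S_r}G(\nu,\nu)=-\frac{m-2}2\cA(r)+(m-1)\cK(r)+\OO(r^{2-m}).
\end{equation}
By (\ref{fluxes}), the nonnegative function $\Scal$ is integrable. As
$\abs\Ric\le\Scal$, so is $\Ric$. Hence $\cK$ and $\cA$ converge, again by (\ref{fluxes}),
and the left-hand side of (\ref{einstein}) goes to zero along a sequence of radii. Thus
$(m-2)\cA_\infty=2(m-1)\cK_\infty$, and (\ref{defmass}) gives the values.
\end{proof}

\subsection{Linking sets.}

Let $\Sigma$ link the circle at infinity, with $\abs\Sigma<\infty$. The empty set is
allowed. Since $\Sigma$ has zero $m$-dimensional measure, $M\setminus\Sigma$ is connected.
By de Rham's theorem, it carries a closed one-form with period $L$ on the circle at
infinity. As $H^1(\XX;\Rl)$ is spanned by $dt$, we can correct this form by an exact one
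so that it equals $d(t-f)$ near infinity, for any prescribed smooth function $f$.

\begin{rem*}
A closed oriented submanifold $\Sigma$ homologous to a large sphere
$S=\{t=0,\ r=R\}$ links the circle at infinity. Indeed, suppose a circle drawn far enough
bounds a real chain $C$. The noncompact hypersurface $\{t=0,\ r\ge R\}$ has boundary $S$
and meets the circle once. So $C\cdot\Sigma=C\cdot S=\pm1$, and $C$ meets $\Sigma$.
\end{rem*}

\section{Minimal graphs over the complement of $\Sigma$.}

In this section, $(M,g)$ is AF with $\Ric\ge0$, and $\Sigma$ is a linking set of finite
area. We put $\delta=\operatorname{dist}(\cdot,\Sigma)$. We fix a smooth closed one-form
$\beta$ on $M\setminus\Sigma$ such that
\begin{equation}\label{beta}
\beta=dt+\OO(r^{9/4-m}).
\end{equation}
The choice $\beta=dt$ near infinity is enough for Theorem \ref{thmA}. The error term will
be useful in section 3.

\subsection{A variational problem.}

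We use three parameters: $\eps\in(0,1]$, a small $\rho>0$ and a large $R$. Let
$\Omega\subset M\setminus\Sigma$ be a smooth compact connected domain, bounded by $S_{3R}$
and by a hypersurface in $\{\delta<\rho^2\}$ that does not depend on $R$, and containing
$B_{3R}\cap\{\delta\ge\rho^2\}$. For $u\in BV(\Omega)$, set
$$
J(u)=\int_\Omega\sqrt{\eps^2+\abs{\beta+Du}^2}+\int_{S_{3R}}\abs u .
$$
This is the relaxed area functional, with zero Dirichlet data on $S_{3R}$ and no condition
near $\Sigma$. It is coercive and lower semicontinuous, so it has a minimizer $u$.

Locally $\beta+du=dv$, and $v/\eps$ minimizes the area of its graph in
$(M\times\Rl,g+dz^2)$. Such minimizers are smooth in the interior: see
\cite[chapter 14]{Giu}, and \cite{Spr} for the interior gradient estimate over a
Riemannian base. In particular $u\in W^{1,1}(\Omega)$. Identifying one-forms and vectors
by $g$, we write
$$
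\alpha=\beta+du,\qquad W=\sqrt{\eps^2+\abs\alpha^2},\qquad n=\alpha/W .
$$
Then $\abs n<1$ and $\Div n=0$. The vertical translates of the graph $\{\eps z=v\}$ form a
minimal foliation of $\Omega\times\Rl$. Its second fundamental form $\II$ does not depend
on $z$.

\begin{lem}\label{bochner}
For every Lipschitz function $\chi$ with compact support in the interior of $\Omega$,
$$
\int\chi\big(\Ric(n,n)+\abs\II^2\big)=\int\nabla^2\chi(n,n),
$$
where $\nabla^2\chi$ is understood as a distribution.
\end{lem}

\begin{proof}
As $\Div n=0$, we have $\nabla_nn=\Div(n\otimes n)$ and
$$\Div(\nabla_nn)=\Ric(n,n)+\Tr(\nabla n\circ\nabla n).$$
The unit normal of the foliation is $N=n-(\eps/W)\partial_z$. It is independent of $z$, so
$\Tr(\nabla n\circ\nabla n)=\Tr(\nabla N\circ\nabla N)$. The endomorphism $\nabla N$ takes
its values in $N^\perp$, where it is the shape operator. The last trace is therefore
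$\abs\II^2$. It remains to integrate by parts twice.
\end{proof}

\subsection{Behaviour at infinity.}

Put $c=(1+\eps^2)^{-1/2}$. We only need $n$ to be close to $cT$ in an average sense.

\begin{lem}\label{average}
There is a constant $C$, independent of $R$, such that
$$
\int_{B_{2R}\setminus B_R}\abs{n-cT}^2\le CR^{3/2}.
$$
\end{lem}

\begin{proof}
Let $W_0=\sqrt{\eps^2+\abs\beta^2}$. In $TM\oplus\Rl$, consider the unit vectors
$\hat n=(\alpha,\eps)/W$ and $\hat n_0=(\beta,\eps)/W_0$. Define
$$
Y=c\,\zeta(r)\,\frac{d\vol_h}{d\vol_g}\,T,\qquad
\hat Y=\big(Y,\sqrt{1-\abs Y^2}\big).
$$
Here $\zeta$ is a cutoff function, equal to $1$ near infinity and to $0$ on a fixed ball.
The ball is taken so large that it contains the inner boundary of $\Omega$ and that
$\abs Y\le(1+c)/2$. The field $Y$ is divergence free for $g$ and tangent to $S_{3R}$, so
$\int_\Omega\ps Y{du}=0$. Differentiating $J((1+s)u)$ at $s=0$, we also find
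$\int_\Omega\ps n{du}=-\int_{S_{3R}}\abs u\le0$. Now
\begin{align*}
\tfrac12W_0\abs{\hat n-\hat n_0}^2&=W_0-W+\ps n{du},\\
\tfrac12W_0\abs{\hat Y-\hat n_0}^2&=W_0-\ps{\hat Y}{(\alpha,\eps)}+\ps Y{du}
\ \ge\ W_0-W+\ps Y{du}.
\end{align*}
After integration, this yields
$$
\int_\Omega W_0\abs{\hat n-\hat n_0}^2\le\int_\Omega W_0\abs{\hat Y-\hat n_0}^2 .
$$
By (\ref{beta}), both $\hat Y$ and $\hat n_0$ equal $(cT,c\eps)+\OO(r^{9/4-m})$, and $W_0$
is bounded near infinity. Since $W_0\ge\eps$ and
$\int_1^{3R}r^{9/2-2m}r^{m-1}dr=\OO(R^{3/2})$, the lemma follows.
\end{proof}

Fix a smooth function $\varphi:\Rl\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Let $\varphi_R=\varphi(r/R)$, extended by $1$ on $B_R$.

\begin{lem}\label{outer}
For fixed $\eps$ and $\rho$, we have
$\displaystyle\lim_{R\to\infty}\int\nabla^2\varphi_R(n,n)=-c^2\cK_\infty$.
\end{lem}

\begin{proof}
The Hessian of $\varphi_R$ is supported in $B_{2R}\setminus B_R$ and is $\OO(R^{-2})$.
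Its Hessian for $h$ vanishes on $T$, so $\nabla^2\varphi_R(T,\cdot)=\OO(R^{-m})$. Lemma
\ref{average} and the Cauchy-Schwarz inequality give
$$
\int\nabla^2\varphi_R(n,n)=c^2\int\nabla^2\varphi_R(T,T)
+\OO(R^{3/4-m/2})+\OO(R^{-1/2}).
$$
Moreover,
$$
\nabla^2\varphi_R(T,T)=-\Gamma^a_{tt}\,\partial_a\varphi_R
=\partial_r\varphi_R\,\big(\tfrac12\partial_rk_{tt}-\partial_t(k_{ti}\nu_i)\big)
+\OO(R^{2-2m}).
$$
Its integral is $\int\partial_r\varphi_R\,\cK(r)\,dr+\OO(R^{2-m})$, which tends to
$-\cK_\infty$.
\end{proof}

\subsection{The main estimate.}

Choose a smooth function $\psi_\rho$, equal to $0$ on $[0,\rho^2]$ and to $1$ on
$[\rho+3\rho^2,\infty)$, such that
$$
0\le\psi_\rho'\le\rho^{-1},\qquad
\psi_\rho''\le2\rho^{-3}\ \text{on }[\rho^2,2\rho^2],\qquad
\psi_\rho''\le0\ \text{on }[2\rho^2,\infty).
$$
Our test function is $\chi=\psi_\rho(\delta)\,\varphi_R$.

\begin{prop}\label{main}
There is a function $e(\rho)$, independent of $\eps$ and tending to zero with $\rho$, such
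that
$$
\limsup_{R\to\infty}\int\chi\big(\Ric(n,n)+\abs\II^2\big)
\le2\pi\abs\Sigma-\frac{\cK_\infty}{1+\eps^2}+e(\rho).
$$
\end{prop}

\begin{proof}
In view of Lemmas \ref{bochner} and \ref{outer}, we must bound the contribution of
$\psi_\rho(\delta)$. The function $\delta$ is an infimum of distance functions to points.
By Hessian comparison, $\nabla^2\delta\le(\delta^{-1}+C)g$ on $\{0<\delta<1\}$, in the
barrier sense and hence as distributions. Since $\abs n\le1$, with $s=\rho+3\rho^2$,
$$
\int\nabla^2(\psi_\rho\circ\delta)(n,n)
\le\frac1\rho\int_{\{\delta<s\}}\Big(\frac1\delta+C\Big)
+\frac2{\rho^3}\vol\{\delta<2\rho^2\}.
$$
The volume $V(\sigma)=\vol\{\delta<\sigma\}$ is at most $\pi(\abs\Sigma+o(1))\sigma^2$ as
$\sigma\to0$. So
$$
\int_{\{\delta<s\}}\frac1\delta=\frac{V(s)}s+\int_0^s\frac{V(\sigma)}{\sigma^2}\,d\sigma
\le2\pi\big(\abs\Sigma+o(1)\big)s,
$$
and the other terms are $\OO(\rho)$.
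\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume $\abs\Sigma<\infty$. The left-hand side in Proposition \ref{main} is
nonnegative. Letting $\rho$ and $\eps$ go to zero, we get $\cK_\infty\le2\pi\abs\Sigma$.
By Lemma \ref{komar}, this is \eqref{smarr}.
\end{proof}

\section{The equality case.}

From now on, $(M,g)$ is untwisted, Ricci flat and not flat. By \cite[Theorem 1]{Min}, its
mass is positive.

\subsection{Preliminaries.}

\begin{lem}\label{cover}
The group $\pi_1(M)$ is finite and generated by the circle at infinity. If $q$ is its
order, the universal cover $\widetilde M$ is an untwisted AF manifold with circle length
$qL$ and mass $\mass$.
\end{lem}

\begin{proof}
The end lifts isometrically to the covering of $M$ associated with the subgroup generated
by the circle. If this covering were not trivial, it would have another end. By the
splitting theorem \cite{CG}, it would be the product of a line and a compact manifold,
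which contradicts the volume growth of $\XX$. So the circle generates $\pi_1(M)$. If it had
infinite order, the empty set would link it, and Theorem \ref{thmA} would give $\mass\le0$.
\end{proof}

\begin{lem}\label{extend}
Let $M_1$, $M_2$ be complete simply connected Ricci flat manifolds. Let $H_1\subset M_1$
and $H_2\subset M_2$ be connected totally geodesic hypersurfaces with chosen unit normals.
Then every isometry $H_1\to H_2$ extends to an isometry $M_1\to M_2$ that matches the
normals.
\end{lem}

\begin{proof}
This is classical. The metrics are real analytic \cite{DK}. In Gaussian coordinates they
read $ds^2+g_s$, and the equation $\Ric=0$ determines the Taylor series of $g_s$ from $g_0$
and $\partial_sg_s|_{s=0}=0$. So the isometry extends locally, and then globally by
analytic continuation \cite[chapter VI, \S6]{KN}.
\end{proof}

\subsection{Barriers.}

We need an estimate on $u$ that is uniform in $\eps$, $\rho$ and $R$. We begin by adjusting
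the function $t$.

\begin{lem}\label{gauge}
There is a function $f(x)$, with $D^lf=\OO(r^{13/4-m-l})$ for $l\le2$, such that
$\tau:=t-f$ satisfies
$$
\Div\frac{\nabla\tau}{\sqrt{\eps^2+\abs{d\tau}^2}}=\OO(r^{-5/2}),
$$
uniformly for $\eps\in(0,1]$.
\end{lem}

\begin{proof}
Let $\bar k$ be the average of $k$ along the circles. The bound on $D^2k$ gives
$D(k-\bar k)=\OO(r^{-m})$, and in particular $\partial_tk=\OO(r^{-m})$. Hence
$\Delta t=-\partial_i\bar k_{it}+\OO(r^{-m})$. The function $\partial_i\bar k_{it}$ is
$\OO(r^{1-m})$ and its gradient is $\OO(r^{-m})$. The Euclidean Laplacian is surjective
between weighted H\"older spaces for non-integer weights larger than $2-m$. So we can solve
$\partial_i\partial_if=-\partial_i\bar k_{it}$ near infinity with the stated bounds.

Then $\Delta\tau$ and $\nabla^2\tau(T,T)$ are $\OO(r^{-11/4})$, while
$\nabla^2\tau=\OO(r^{-7/4})$. The vector field in the statement is $n_0=cT+\OO(r^{-3/4})$.
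Its divergence is
$(\eps^2+\abs{d\tau}^2)^{-1/2}\big(\Delta\tau-\nabla^2\tau(n_0,n_0)\big)$, hence the claim.
\end{proof}

We now take $\beta=d\tau$ near infinity, which is allowed by (\ref{beta}). In the
coordinates $(x,\tau)$, with $h'=dx^2+d\tau^2$, we have $g-h'=\OO(r^{-3/4})$ and
$Dg=\OO(r^{-7/4})$.

\begin{lem}\label{barrier}
There are $r_1$ and $C$, independent of $\eps$, $\rho$ and $R$, such that
$\abs u\le Cr^{-1/4}$ for $r_1\le r\le3R$.
\end{lem}

\begin{proof}
We use barriers of catenoid type. For $r\ge r_1$, set
$$
\lambda(r)=\Big(\frac{r_1}r\Big)^{5/4},\qquad
w(r)=\sqrt{1+\eps^2}\int_r^\infty\frac{\lambda}{\sqrt{1-\lambda^2}}\le C(r_1)\,r^{-1/4}.
$$
Let $\alpha^+=d(\tau+w)$, $W^+=\sqrt{\eps^2+\abs{\alpha^+}^2}$ and $n^+=\alpha^+/W^+$. Then
$\Div n^+$ is the mean curvature of the hypersurface $\{\eps z=\tau+w\}$. For the flat
metric $h'+dz^2$, this mean curvature is $-(m-\frac94)\lambda/r$, and the second
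fundamental form is $\OO(\lambda/r)$. The unit conormal $\xi$ lies within $2\lambda$ of
the unit conormal $\xi_0$ of $\{\eps z=\tau\}$.

For the metric $g+dz^2$, we therefore have
$$
\Div n^+=-\Big(m-\frac94\Big)\frac\lambda r+\OO(r^{-7/4}\lambda)+P(\xi),
$$
where $P(\xi)$ is the mean curvature, at the same point, of the coordinate hyperplane with
conormal $\xi$. The function $P$ is smooth in $\xi$ and linear in the Christoffel symbols.
By Lemma \ref{gauge},
$$
\abs{P(\xi)}\le\abs{P(\xi_0)}+Cr^{-7/4}\lambda\le C\big(r^{-5/2}+r^{-7/4}\lambda\big).
$$
Since $\lambda/r=r_1^{5/4}r^{-9/4}$, we can fix $r_1$ so large that $\Div n^+<0$ for
$r>r_1$. Note that $n^+$ extends continuously to $S_{r_1}$, where it equals
$-\nabla r/\abs{\nabla r}$.

Let $p=(u-w)_+$ on $U=B_{3R}\setminus B_{r_1}$. Let $\tilde u$ be equal to $u-p$ on $U$ and
to $u$ elsewhere. As $w>0$,
$$
J(\tilde u)-J(u)=\int_{\{p>0\}}(W^+-W)+\int_{S_{r_1}}p-\int_{S_{3R}}p .
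$$
By convexity, $W^+-W\le-\ps{n^+}{dp}$ on $\{p>0\}$. The divergence theorem gives
$$
-\int_U\ps{n^+}{dp}\le\int_Up\Div n^+-\int_{S_{r_1}}p+\int_{S_{3R}}p .
$$
So $0\le J(\tilde u)-J(u)\le\int_Up\Div n^+$, which forces $p=0$. The bound $u\ge-w$ is
proved in the same way.
\end{proof}

\subsection{Totally geodesic slices.}

\begin{lem}\label{slices}
Assume equality holds in \eqref{smarr}. Then, for some $r_2$, there are bounded functions
$F^0,F^1,\dots$ on $\{\abs x>r_2\}$, with gradient at most $1$, whose graphs
$H_l=\{\tau=F^l(x)\}$ are totally geodesic. For $l\ge1$ we have $F^l\ge F^0$ and
$F^l\not\equiv F^0$, and $F^l\to F^0$ smoothly on compact sets.
\end{lem}

\begin{proof}
By Proposition \ref{main}, we can choose $\eps_p\to0$, $\rho_p\to0$ and $R_p\to\infty$ so
that the corresponding minimizers $u_p$ satisfy
\begin{equation}\label{small}
\int\chi_p\abs{\II_p}^2\longrightarrow0 .
\end{equation}
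We work on the universal cover of the end, where $\tau$ is real valued. The minimal graph
$\Gamma_p=\{\eps_pz=\tau+u_p\}$ bounds a perimeter minimizing set. By Lemma \ref{barrier},
it lies in the slab $\abs{\tau-\eps_pz}\le Cr^{-1/4}$.

Rescale a ball of radius $r/2$, centred at a point of $\Gamma_p$, to unit size. For large
$r$, the metric is $C^1$ close to the Euclidean one and the slab is thin. De Giorgi's
regularity theorem then applies (see \cite[part III]{Mag}). It provides $r_2$, independent
of $p$, such that for $r_2\le r\le R_p$ and large $p$, the hypersurface $\Gamma_p$ is a
graph $\tau=F_p(x,z)$ with $\abs{DF_p}\le1$. By Schauder theory, all derivatives of $F_p$
are bounded when $x$ stays in a compact set, uniformly in $z$ and $p$.

We have $F_p(x,z+L/\eps_p)=F_p(x,z)+L$, and $\partial_z$ is nowhere tangent to $\Gamma_p$.
So $\partial_zF_p>0$. This function solves the linearized minimal surface equation, so it
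satisfies a Harnack inequality with constants independent of $p$. It is also the Jacobian
of the projection $(x,z)\mapsto(x,F_p(x,z))$ from $\Gamma_p$ to the end.

Fix $x_0$ with $\abs{x_0}=2r_2$ and let $D$ be the unit ball around $x_0$. Define $z_p(s)$
by $F_p(x_0,z_p(s))=s$, and put
$$Q_p(z)=\int_{D\times[z-1,z+1]}\abs{\II_p}^2 .$$
By the Harnack inequality and periodicity,
\begin{align*}
\int_0^LQ_p(z_p(s))\,ds
&=\int_0^{L/\eps_p}Q_p(z)\,\partial_zF_p(x_0,z)\,dz\\
&\le C\int_{D\times[0,L/\eps_p]}\abs{\II_p}^2\,\partial_zF_p\,dx\,dz
\le C\int_{D\times\Sph^1}\abs{\II_p}^2\,d\vol_g .
\end{align*}
This tends to zero by (\ref{small}). Along a subsequence, $Q_p(z_p(s))\to0$ for almost
every $s\in(0,L)$. Pick such values $s_0$ and $s_1>s_2>\dots$, with $s_l\to s_0$.

By a diagonal argument, we may assume that each sequence $F_p(x,z_p(s_l)+z)$ converges
smoothly on compact sets to a function $F^l(x,z)$. This limit is bounded, because
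$\eps_pz_p(s_l)$ is bounded. Its graph is minimal, hence real analytic. It is totally
geodesic on an open set, hence everywhere. So its normal makes a constant angle with the
parallel field $\partial_z$. As $F^l$ is bounded in $z$, this angle is a right angle, and
$F^l$ depends only on $x$. Thus $H_l$ is totally geodesic.

Finally, $F^l\ge F^0$ because $\partial_zF_p>0$, and $F^l(x_0)=s_l$. The difference
$F^l-F^0$ solves a linear elliptic equation with locally bounded coefficients, so it tends
to zero by the Harnack inequality and Schauder estimates.
\end{proof}

\subsection{From reflections to the Schwarzschild metric.}

We recall the uniqueness theorem for static black holes \cite{Isr,BM,GIS}. \emph{Let
$(N^m,g_N)$, $3\le m\le7$, be connected and asymptotically Euclidean, with one end and a
compact nonempty boundary. Suppose that a function $V\ge0$ vanishes exactly on the
boundary, tends to a positive constant at infinity, and solves}
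\begin{equation}\label{static}
\nabla^2V=V\Ric_{g_N},\qquad\Delta V=0 .
\end{equation}
\emph{Then $(N,g_N)$ is isometric to a slice $\{t=0,\ r\ge\gamma\}$ of a Schwarzschild
manifold.} The expansions at infinity used in these references follow from (\ref{static})
and asymptotic flatness; see for instance \cite{HMM}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume $(M,g)$ is not flat. We regard the graphs $H_l$ as hypersurfaces in the end of
$\widetilde M$ (Lemma \ref{cover}).

\emph{Step 1: $H_0$ is asymptotically Euclidean.} Write it as $t=\Phi(x)$, with
$\Phi=F^0+f$. As $H_0$ is totally geodesic and $D\Phi$ is bounded, $D^2\Phi$ is controlled
by the Christoffel symbols: $D^2\Phi=\OO(r^{1-m})$. Since $\Phi=\OO(r^{1/4})$, we get
$D\Phi=\OO(r^{2-m})$. Differentiating the equation gives $D^3\Phi=\OO(r^{-m})$. So the
induced metric is asymptotically Euclidean of order $m-2$, and the upward unit normal
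tends to $T$.

\emph{Step 2: a Killing field.} By Lemma \ref{extend}, the reflection in $H_l$ extends to
an isometric involution $\sigma_l$ of $\widetilde M$. The isometry group of $\widetilde M$
is a compact Lie group, for it preserves the compact set where $\abs\Rm$ is maximal. By
Lemma \ref{slices}, the isometries $\phi_l=\sigma_l\sigma_0$ converge to the identity and
differ from it for large $l$. Write $\phi_l=\exp(\theta_lK_l)$, with $\theta_l\to0^+$ and
$K_l$ of norm one in the Lie algebra. A subsequence of $K_l$ converges to a Killing field
$K\ne0$. From $\sigma_0\phi_l\sigma_0=\phi_l^{-1}$, we get $(\sigma_0)_*K=-K$.

Let $H$ be the component of the fixed set of $\sigma_0$ that contains $H_0$. It is a
complete, properly embedded, totally geodesic hypersurface. As $\widetilde M$ is simply
connected, $H$ is two-sided and separates $\widetilde M$. Let $\mathbf n$ be the unit
normal that points upward on $H_0$. Along $H$, we have $K=V\mathbf n$ for some function
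$V$, and $\nabla K$ is determined by $dV$. Hence $V$ and $dV$ have no common zero. Where
$V\ne0$, the flow of $K$ puts the metric in the form $g_H+V^2ds^2$. So $V$ solves
(\ref{static}) on $H$.

\emph{Step 3: $K$ at infinity.} The hypersurface $H_l$ lies above $H_0$, so $\phi_l$ moves
the points of $H_0$ upward. Thus $V\ge0$ on $H_0$. A nonnegative harmonic function on an
asymptotically Euclidean end has a finite limit $V_\infty$, and its gradient tends to zero.
Every point of the end is at bounded distance from $H_0$, and
$\abs{\nabla^2K}\le C\abs\Rm\abs K$. Therefore $K=V_\infty T+o(1)$ on the whole end. Since
$\abs K^2$ is subharmonic and not identically zero, $V_\infty>0$.

\emph{Step 4: the ends of $H$.} As $K$ is normal to $H$, the far part of $H$ is almost
orthogonal to $T$. It is thus a finite covering of an exterior domain of $\Rl^m$, that is,
a finite union of graphs. Their number is even, because $H$ separates. Let $\ell$ be a
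unit speed geodesic leaving $H$ orthogonally at a far point, and let $s>0$ be its first
return time to $H$. Then $\ell(-s)=\sigma_0\ell(s)=\ell(s)$. We obtain a loop of length
$2s$ that is almost tangent to $T$, so $2s\ge qL-o(1)$. Consequently, there are exactly
two graphs. On the second one, $\mathbf n$ tends to $-T$ and $V$ tends to $-V_\infty$.

\emph{Step 5: conclusion.} The set $N=\{V\ge0\}\subset H$ has a single end and a smooth,
compact, nonempty boundary. It is connected by the maximum principle. By the static
uniqueness theorem, it is isometric to a Schwarzschild slice. Lemma \ref{extend} now shows
that $\widetilde M$ is a Schwarzschild manifold, with isometry group $O(2)\times O(m)$.
Deck transformations have bounded displacement, so they belong to the factor $O(2)$ and fix
the sphere $\{r=\gamma\}$. As they act freely, $q=1$.
\end{proof}

\section{Time symmetric instantons.}

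We use the Riemannian Penrose inequality \cite{HI,Bra,BL} in the following form.
\emph{Let $(H^m,g_H)$, $3\le m\le7$, be complete and asymptotically Euclidean, with
nonnegative scalar curvature. Fix an end, with ADM mass $\mass_{ADM}$. Let $\Sigma$ be a
compact minimal hypersurface that encloses the other ends and is outer minimizing. Then}
\begin{equation}\label{penrose}
\abs\Sigma\le\omega_m\,(2\mass_{ADM})^{\frac{m-1}{m-2}} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
The reflection lifts to an isometry of $\widetilde M$ that is $(x,t)\mapsto(x,-t)$ near
infinity, with $t\in\Rl/qL\Ir$. Its fixed set consists there of the slices $t=0$ and
$t=qL/2$. Let $H$ be the component of the fixed set that contains the first slice. It
separates $\widetilde M$, so it meets the circle at infinity an even number of times, and
it contains the second slice too. Thus $H$ is complete and totally geodesic, with two
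asymptotically Euclidean ends. By the Gauss equation, its scalar curvature vanishes.

The ADM mass of the first end is
$$
\frac1{2(m-1)\omega_m}\lim_{R\to\infty}\int_{\{r=R,\ t=0\}}
(\partial_jk_{ij}-\partial_ik_{jj})\,\nu_i .
$$
Since $\partial_tDk=\OO(r^{-m})$, the integral equals $\cA(R)/L+\OO(R^{-1})$, where $\cA$
is computed on $M$. By Lemma \ref{komar}, this ADM mass is $\mass$.

Minimize the area among the boundaries in $H$ that separate the two ends. Large spheres
are barriers and $m\le7$, so there is a smooth compact minimizer $\Sigma$. It is outer
minimizing. The part of $H$ outside $\Sigma$ is a properly embedded, two-sided hypersurface
of $\widetilde M\setminus\Sigma$, and it meets the circle at infinity exactly once. So
$\Sigma$ links that circle. Theorem \ref{thmA} on $\widetilde M$ and (\ref{penrose}) give
$$
(m-2)\,\omega_m\,qL\,\mass\le2\pi\abs\Sigma\le2\pi\,\omega_m\,(2\mass)^{\frac{m-1}{m-2}} .
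$$
As $\mass>0$, we deduce
$$(2\mass)^{\frac1{m-2}}\ge\frac{(m-2)\,qL}{4\pi},$$
which implies the stated bound. If equality holds in the theorem, then $q=1$ and $\Sigma$
saturates \eqref{smarr}. By Theorem \ref{thmB}, $(M,g)$ is the Schwarzschild manifold. The
converse is clear.
\end{proof}

\begin{rem*}
Combining Theorems \ref{thmA} and \ref{thmC}, we see that every linking set in such a
manifold has area at least $\omega_m\big((m-2)L/4\pi\big)^{m-1}$. In dimension four, this
reads $\abs\Sigma\ge L^2/4\pi$. Equality is possible only in the Schwarzschild manifold.
\end{rem*}

\section{Examples.}

\subsection{Schwarzschild metrics.}

For $g_\gamma$, one finds $\cK_\infty=\frac12(m-2)\omega_mL\gamma^{m-2}$, so that
$\mass=\frac12\gamma^{m-2}$. The sphere $\{r=\gamma\}$ links the circle at infinity and
saturates \eqref{smarr}. The constants in the three theorems are therefore optimal. The
foliation that the proof approximates is given by the totally geodesic slices
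$t=\text{const}$.

\subsection{Kerr metrics.}

Let $m=3$ and $0\le a<r_0$. Put $2p=(r_0^2-a^2)/r_0$, $U=r^2-a^2\cos^2\theta$ and
$Z=r^2-2pr-a^2$. The Kerr metric is given for $r\ge r_0$ by
$$
g=U\Big(\frac{dr^2}Z+d\theta^2\Big)+\frac ZU\big(dt-a\sin^2\theta\,d\phi\big)^2
+\frac{\sin^2\theta}U\big((r^2-a^2)\,d\phi+a\,dt\big)^2 .
$$
It defines a Ricci flat AF metric on $\Rl^2\times\Sph^2$, twisted when $a>0$, with
$\mass=p$ and $L=4\pi r_0(r_0^2-a^2)/(r_0^2+a^2)$. The sphere $\Sigma=\{r=r_0\}$ has area
$8\pi pr_0$. Hence
$$
\frac{\abs\Sigma}{2L\mass}=\frac{r_0^2+a^2}{r_0^2-a^2},\qquad
\frac{8\pi\mass}L=1+\frac{a^2}{r_0^2}.
$$
So \eqref{smarr} is strict as soon as the metric rotates. The bound of Theorem \ref{thmC}
also holds for these metrics, although the theorem does not cover them.

\subsection{Reissner-Nordstr\"om metrics.}

Let $m=3$. Given $L$ and any $r_0>0$, put
$$
p=r_0-\frac{2\pi r_0^2}L,\qquad
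E(r)=1-\frac{2p}r-\frac{r_0^2-2pr_0}{r^2}.
$$
The metric $E^{-1}dr^2+E\,dt^2+r^2g_{\Sph^2}$, with $r\ge r_0$ and $t\in\Rl/L\Ir$, is
smooth, complete and scalar flat on $\Rl^2\times\Sph^2$. It is time symmetric and has mass
$p$. For $r_0<L/4\pi$, the sphere $\{r=r_0\}$ violates \eqref{smarr}. Moreover
$p\le L/8\pi$, with equality only for the Schwarzschild value $r_0=L/4\pi$. Thus the
assumptions on the Ricci curvature in Theorems \ref{thmA} and \ref{thmC} cannot be replaced
by $\Scal=0$. In this family, the Schwarzschild metric has the largest mass.

\end{document}
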